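\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\usepackage[british]{babel}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\colim}{colim}
\newcommand*{\K}{\textup{K}}
\newcommand*{\KK}{\textup{KK}}
\newcommand*{\E}{\textup{E}}
\newcommand*{\KU}{\textup{KU}}
\newcommand*{\ku}{\textup{ku}}
\newcommand*{\XK}{\textup{XK}}
\newcommand*{\OK}{\mathbb{O}\textup{K}}
\newcommand*{\FKR}{\textup{FK}_{\mathcal R}}
\newcommand*{\bK}{\mathbf{K}}
\newcommand*{\Cx}{\mathsf{C}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\N}{\mathbb{N}}
\newcommand*{\Open}{\mathbb{O}}
\newcommand*{\Lat}{\mathbb{L}}
\newcommand*{\Compacts}{\mathbb{K}}
\newcommand*{\Boot}{\mathcal{B}}
\newcommand*{\Cuntz}{\mathcal{O}}
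\newcommand*{\KKcat}{\mathfrak{KK}}
\newcommand*{\op}{\mathrm{op}}
\newcommand*{\Cstar}{\texorpdfstring{$C^*$\nobreakdash-}{C*-}}
\newcommand*{\Star}{$^*$\nobreakdash-}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\title{Kirchberg $X$-algebras with real rank zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stable and unital separable nuclear purely infinite \Cstar{}algebras of real rank zero with ideals in the bootstrap class are classified by an algebraic invariant, and its range is determined. No restriction is placed on the primitive ideal space or on the index maps. When there are finitely many ideals, the invariant consists of $\K$-groups of ideals and one class in $\Ext^2$, and a universal coefficient theorem is obtained. It follows that reduced filtered $\K$-theory classifies purely infinite graph \Cstar{}algebras with finitely many ideals.
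\end{abstract}

\maketitle

\section{Introduction}

Kirchberg's classification theorem \cite{Kirchberg,Gabe} reduces the isomorphism problem for stable separable nuclear $\Cuntz_\infty$-absorbing \Cstar{}algebras with primitive ideal space~$X$ to the question of $\KK(X)$-equivalence. Algebraic answers to this question have required a restriction on~$X$ or on the algebras. There are universal coefficient theorems for certain finite spaces \cite{MN:Filtrated,BK} and for totally disconnected compact spaces~\cite{DM}. Algebras of real rank zero with at most four primitive ideals are treated in \cite{ARR1,ARR2}. Following Bousfield~\cite{Bousfield} and Wolbert~\cite{Wolbert}, Bentmann and Meyer add an obstruction class in $\Ext^2$ to $\K$-theory; this handles finite unique path spaces~\cite{BM1} and purely infinite graph \Cstar{}algebras \cite{BM1,BM2}. For arbitrary finite~$X$, Bentmann~\cite{Bentmann} has classified the Kirchberg $X$-algebras in the bootstrap class that have both real rank zero and intermediate cancellation, that is, vanishing exponential maps and vanishing index maps. His range result for this class assumes that~$X$ is a unique path space.

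In this article we remove intermediate cancellation, the finiteness of~$X$ and the unique path assumption. Our main result, Theorem~\ref{thm:main}, is a classification of all stable or unital separable nuclear purely infinite \Cstar{}algebras of real rank zero whose ideals belong to the bootstrap class, together with the range of the invariant.

For finite~$X$, the result reads as follows (Theorem~\ref{thm:finite}). The groups $\K_i(A(U_x))$, where $U_x$ is the smallest open neighbourhood of~$x$, form modules $\XK_i(A)$ over the incidence algebra of~$X$. There is a natural class $\delta(A)\in\Ext^2(\XK_0(A),\XK_1(A))$, and these three data classify in real rank zero. The classes that occur are those represented by a homomorphism between two flabby cosheaves. With the roles of $\K_0$ and~$\K_1$ exchanged, the same holds for algebras with intermediate cancellation. Thus either of the two hypotheses in~\cite{Bentmann} suffices by itself. They cannot both be dropped (Example~\ref{exa:diamond}).

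In this generality there is no bound, independent of~$X$, on the projective dimension of $\XK_0(A)$. So we do not resolve the $\K$-groups. Instead we observe that the exponential maps vanish precisely when \emph{connective} $\K$-theory satisfies excision on the ideals of~$A$. Dividing connective $\K$-theory by the Bott element gives a chain complex $\Cx(A)$ with homology $\K_0$ and~$\K_1$. Excision allows us to apply the filtration argument of \cite[Lemma~4.6]{Bentmann} to this complex, which turns out to have projective dimension at most two. In these dimensions, connective $\K$-theory is close enough to ordinary homology to give a universal coefficient theorem (Theorem~\ref{thm:uct}).

For infinite~$X$, the dimension may rise to three, and~$\delta(A)$ is no longer enough (Example~\ref{exa:infinite}). We need exactly one further class~$k(A)$, which ranges over a torsor under $\Ext^3$. A computation in Mac Lane cohomology shows that it is a morphism out of an explicit chain complex built from~$\Cx(A)$, so that the invariant remains algebraic. The class~$k(A)$ is redundant if the $\K_1$-groups of the subquotients are torsion-free or if the relevant $\K$-groups are finitely generated.

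We pass between \Cstar{}algebras and diagrams of $\K$-theory spectra as in \cite{Bentmann:n-order,Bunke}. Infinite spaces are reached through the approximation theorem of Dadarlat and Meyer~\cite{DM} and the results of Gabe \cite{Gabe,Gabe:Lifting}; compare the proof of \cite[Theorem~7.1]{BM2}.

As an application, we show that reduced filtered $\K$-theory strongly classifies purely infinite graph \Cstar{}algebras with finitely many ideals. This is the purely infinite case of a conjecture of Eilers, Restorff and Ruiz \cite[Conjecture~1.1]{ERR}. Earlier results cover unital algebras \cite{Restorff,CRR,ERRS} and special primitive ideal spaces \cite{ABK1,ARR2}. We deduce a permanence result for extensions, known before under intermediate cancellation~\cite{Bentmann} and for Cuntz--Krieger algebras~\cite{Bentmann:Extensions}.

\section{Preliminaries}

Let $X$ be a second countable $T_0$-space and $\Open(X)$ its lattice of open subsets. We follow~\cite{MN:Bootstrap} for \Cstar{}algebras over~$X$, their ideals~$A(U)$ and subquotients~$A(Y)$, the category $\KKcat(X)$, and the bootstrap classes $\Boot$ and, for finite~$X$, $\Boot(X)$. A \emph{Kirchberg $X$-algebra} is a tight, separable, nuclear, $\Cuntz_\infty$-absorbing \Cstar{}algebra over~$X$. In real rank zero or with finitely many ideals, $\Cuntz_\infty$-absorption is equivalent to pure infiniteness (see~\cite{PR}). We say that $A$ has \emph{ideals in~$\Boot$} if every $A(U)$ belongs to~$\Boot$. For nuclear~$A$ and finite~$X$, this holds if and only if all $A(\{x\})$ belong to~$\Boot$, if and only if $A$ belongs to $\Boot(X)$ \cite[Corollary~4.13]{MN:Bootstrap}.

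We fix a countable basis $\Lat\subseteq\Open(X)$ that contains~$\emptyset$ and is closed under finite unions and intersections. It contains all compact open sets, and it equals $\Open(X)$ if $X$ is finite. When the compact open sets form a basis, the lattice they generate is a canonical choice.

Let $R$ be the periodic $\K$-theory spectrum~$\KU$, its connective cover~$\ku$, or~$\Z$. An \emph{$R$-diagram} on a partially ordered set~$P$ is a functor from~$P$ to the stable $\infty$-category of $R$-module spectra~\cite{Lurie}. Unless stated otherwise, $P=\Lat$. We write $[M,N]$ for homotopy classes of morphisms and $\Sigma$ for the shift that raises degrees. The homotopy groups $\pi_iM$ are \emph{$P$-modules}, that is, functors from~$P$ to Abelian groups. The homotopy category of $\Z$-diagrams is the derived category of $P$-modules. We call its objects \emph{complexes} and put $\Ext^i(C,G)=[C,\Sigma^iG]$. For $p\in P$, the diagram~$R_p$ has the value~$R$ at all $q\geq p$ and is zero elsewhere; it satisfies $[R_p,M]=\pi_0M(p)$. Direct sums of such diagrams are called \emph{free}. For $U\subseteq V$ in~$\Lat$, we let $M(V,U)$ be the cone of $M(U)\to M(V)$.

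\begin{definition}
A diagram $M$ is a \emph{homotopy cosheaf} if $M(\emptyset)\simeq0$, if the map $M(U,U\cap V)\to M(U\cup V,V)$ is an equivalence for all $U,V\in\Lat$, and if $\colim M(U_i)\to M(U)$ is an equivalence for every increasing sequence in~$\Lat$ with union $U\in\Lat$. A \emph{$\K$-cosheaf} is a homotopy cosheaf of $\KU$-modules with countable homotopy groups. A \emph{flabby cosheaf} is a countable $\Lat$-module with injective structure maps that is a homotopy cosheaf when placed in degree zero.
\end{definition}

For finite~$X$, these are the flabby cosheaves of~\cite{Bentmann}, without the grading. In this case we write $X^\op$ for the set of all~$U_x$, ordered by inclusion. Its modules are the modules over the incidence algebra~$\Z X$.

\begin{lemma}\label{lem:kan}
Let $X$ be finite. Restriction is an equivalence from homotopy cosheaves to diagrams on~$X^\op$. Morphisms from a homotopy cosheaf to any diagram on $\Open(X)$ correspond bijectively to morphisms between the restrictions.
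\end{lemma}

\begin{proof}
Left Kan extension from $X^\op$ preserves colimits and takes the free generators to the homotopy cosheaves $R_{U_x}$. So all its values are homotopy cosheaves. A morphism of homotopy cosheaves that is an equivalence at all~$U_x$ is an equivalence, since any other non-empty open set is a union of two smaller ones. Hence every homotopy cosheaf is the left Kan extension of its restriction.
\end{proof}

In particular, a $\K$-cosheaf on a finite space is the colimit of a sequence of finite cell diagrams with cells $\Sigma^i\KU_{U_x}$: attach cells one at a time to hit generators and to kill relations.

Topological $\K$-theory lifts to a functor from \Cstar{}algebras to $\KU$-modules that takes extensions to cofibre sequences and preserves inductive limits (see~\cite{LN}). Applying it to the ideals $A(U)$ of a separable \Cstar{}algebra over~$X$ gives a $\K$-cosheaf $\bK(A)$. We write $\OK_i(A)=\pi_i\bK(A)$, and $\XK_i(A)$ for its restriction to~$X^\op$ if $X$ is finite. The following is the $\KK$-version of \cite[Proposition~4.5]{Bentmann:n-order}.

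\begin{proposition}\label{pro:comparison}
Let $X$ be finite. Then $\bK$ extends to $\KKcat(X)$, compatibly with continuous maps of finite spaces. The map $\KK_0(X;A,B)\to[\bK(A),\bK(B)]$ is bijective if $A$ belongs to $\Boot(X)$. Every $\K$-cosheaf is equivalent to $\bK(A)$ for a stable Kirchberg $X$-algebra~$A$ in $\Boot(X)$.
\end{proposition}

\begin{proof}
The functor $\bK$ to the homotopy category is homotopy invariant, stable and split exact. The first claim therefore follows from the universal property of $\KKcat(X)$ \cite[\S3]{MN:Bootstrap}. The extension preserves mapping cone triangles and countable direct sums. It takes the generator $i_x\mathbb C$ of $\Boot(X)$ to $\KU_{U_x}$, and for this generator both groups in question are $\K_0(B(U_x))$. The Five Lemma gives the second claim. Hence the image of $\Boot(X)$ is closed under cones and countable sums, so that it contains all $\K$-cosheaves. Finally, every object of $\Boot(X)$ is $\KK(X)$-equivalent to a stable Kirchberg $X$-algebra \cite[Corollary~5.5]{MN:Bootstrap}.
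\end{proof}

\begin{proposition}\label{pro:isomorphism}
Let $A$ and~$B$ be stable Kirchberg $X$-algebras with ideals in~$\Boot$, and let $f\colon\bK(A)\to\bK(B)$ be an equivalence. There is a \Star{}isomorphism $\alpha\colon A\to B$ over~$X$ with $\OK_*(\alpha)=\pi_*f$. If $X$ is finite, we may arrange that $\bK(\alpha)=f$.
\end{proposition}

\begin{proof}
An invertible class in $\KK_0(X;A,B)$ lifts to a \Star{}isomorphism over~$X$ by Kirchberg's theorem \cite[Theorem~G]{Gabe}. With Proposition~\ref{pro:comparison}, this settles the finite case.

In general, extend $f$ to $\Lat\cup\{X\}$ by taking the colimit over~$\Lat$. Enumerate~$\Lat$ and let $X_n$ be the finite $T_0$-quotient of~$X$ whose topology is generated by the first~$n$ sets. By Proposition~\ref{pro:comparison}, the restrictions of~$f$ give compatible classes in $\KK_0(X_n;A,B)$, and hence in $\E_0(X_n;A,B)$. The map $\E_0(X;A,B)\to\varprojlim\E_0(X_n;A,B)$ is onto \cite[Theorem~3.2]{DM}; let $e$ be a preimage. It induces $\pi_*f$ on $\K_*(A(U))$ for $U\in\Lat$. By continuity and the universal coefficient theorem, it induces an invertible class in $\E_0(A(U),B(U))$ for every open~$U$. So $e$ is invertible \cite[Theorem~3.10]{DM}. For tight separable nuclear algebras, the natural map from $\KK(X)$ to $\E(X)$ is bijective~\cite{Gabe:Lifting}. Thus Kirchberg's theorem applies to~$e$.
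\end{proof}

\section{Vanishing exponential maps}

In this section, we attach a complex to every $\KU$-diagram and bound its projective dimension when the exponential maps vanish.

Let $N$ be a $\KU$-diagram and $M=\tau_{\geq0}N$ its connective cover, a $\ku$-diagram. The Bott element~$u$ identifies $\Sigma^2M$ with $\tau_{\geq2}N$. Since $\ku/u=\Z$, the cone
\[
 \Cx(N)=M/u=\Z\otimes_\ku M
\]
is a complex. It has $H_0=\pi_0N$, $H_1=\pi_1N$ and no other homology, and it fits into an exact triangle of $\ku$-diagrams
\begin{equation}\label{eq:bott}
 \Sigma^2M\xrightarrow{u}M\xrightarrow{r}\Cx(N)\xrightarrow{\partial}\Sigma^3M.
\end{equation}
We put $\Cx(A)=\Cx(\bK(A))$. Recall that a complex with homology in degrees $0$ and~$1$ is determined by a class $\delta\in\Ext^2(H_0,H_1)$, and that every class occurs. A pair of module maps $(\varphi_0,\varphi_1)$ is induced by a morphism of complexes if and only if $\delta'\varphi_0=\varphi_1\delta$.

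\begin{definition}
A $\K$-cosheaf $N$ has \emph{vanishing exponential maps} if $\pi_0N(V)\to\pi_0N(V,U)$ is onto for all $U\subseteq V$ in~$\Lat$. A complex~$C$ is \emph{admissible} if it is a homotopy cosheaf with countable homology and $H_iC(V,U)=0$ for all $U\subseteq V$ in~$\Lat$ and all $i\neq0,1$.
\end{definition}

For $N=\bK(A)$, the first condition passes to all open sets $U\subseteq V$ by continuity. By \cite[Theorem~4.2]{PR}, a Kirchberg $X$-algebra~$A$ has real rank zero if and only if $X$ has a basis of compact open sets and $\bK(A)$ has vanishing exponential maps.

\begin{lemma}\label{lem:admissible}
Let $N$ be a $\K$-cosheaf with vanishing exponential maps. Then $\Cx(N)$ is admissible, and $H_i\Cx(N)(V,U)\cong\pi_iN(V,U)$ naturally for $i=0,1$.
\end{lemma}

\begin{proof}
The map $M(V,U)\to\tau_{\geq0}N(V,U)$ is bijective on~$\pi_i$ for $i\geq1$ by the Five Lemma. On~$\pi_0$, it is the inclusion of the image of $\pi_0N(V)$, which is onto by assumption. So it is an equivalence, and $\Cx(N)(V,U)\simeq\Cx(N(V,U))$. Both claims follow because truncation commutes with filtered colimits.
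\end{proof}

\begin{lemma}\label{lem:dimension}
Let $C$ be an admissible complex and $G$ an $\Lat$-module. Then $\Ext^i(C,G)=0$ for $i\geq4$. Moreover, $\Ext^3(C,G)=0$ in each of the following cases:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X$ is finite;
\item all the groups $H_1C(V,U)$ are torsion-free;
\item all the groups $H_1C(V,U)$ and $G(U)$ are finitely generated.
\end{enumerate}
If $X$ is finite and all $H_1C(U_x,U_x\setminus\{x\})$ are free, then also $\Ext^2(C,G)=0$.
\end{lemma}

\begin{proof}
Write $\Lat$ as an increasing union of finite sublattices~$\Lat_n$ containing~$\emptyset$. Let $r_nU$ be the largest element of~$\Lat_n$ contained in~$U$ and put $C_n(U)=C(r_nU)$. Then $C=\colim C_n$.

Fix~$n$ and a maximal chain $\emptyset=V_0\subsetneq\dotsb\subsetneq V_\ell$ in~$\Lat_n$. If $W\in\Lat_n$ is contained in~$V_j$ but not in~$V_{j-1}$, then $W\cup V_{j-1}=V_j$. By distributivity, there is a smallest such set~$W_j$. Filter~$C_n$ by the complexes $U\mapsto C(r_nU\cap V_j)$. The $j$th cone has the value $C(r_nU\cap V_j,r_nU\cap V_{j-1})$ at~$U$. This vanishes unless $W_j\subseteq U$, in which case its natural map to $L_j=C(V_j,V_{j-1})$ is an equivalence. So the $j$th cone is $\Z_{W_j}\otimes L_j$. As $L_j$ is a complex of Abelian groups with homology in degrees $0$ and~$1$,
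\[
 \Ext^2(\Z_{W_j}\otimes L_j,G)\cong\Ext^1_\Z\bigl(H_1L_j,G(W_j)\bigr),
\]
and the higher $\Ext$-groups vanish. Hence $\Ext^i(C_n,G)=0$ for $i\geq3$. For finite~$X$ we may take $\Lat_n=\Lat$, and then the~$L_j$ are the complexes $C(U_x,U_x\setminus\{x\})$. This proves~(a) and the last assertion.

In general, the Milnor sequence gives $\Ext^i(C,G)=0$ for $i\geq4$ and
\[
 \Ext^3(C,G)\cong\varprojlim\nolimits^1\Ext^2(C_n,G).
\]
In case~(c), the groups $\Ext^2(C_n,G)$ are finite, so that $\varprojlim^1$ vanishes.

In case~(b), resolve~$C$ by countable free modules~$Q_i$, $i\geq0$, and put $F=\coker(Q_2\to Q_1)$. Then $C\simeq(F\to Q_0)$, and $Q_{\geq1}$ resolves~$F$. Let $T$ be a contravariant functor from~$\Lat$ to Abelian groups. The second homology of the derived tensor product of~$T$ with $\Z_{W_j}\otimes L_j$ is $\Tor_1^\Z(T(W_j),H_1L_j)=0$. Passing to extensions and to the colimit, we get $\Tor_1(T,F)=H_2(T\otimes Q)=0$. So $F$ is flat and countably presented. It is therefore a sequential colimit of projective modules and has projective dimension at most one (compare~\cite{Jensen}). Thus $\Ext^3(C,G)=0$.
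\end{proof}

\begin{lemma}\label{lem:postnikov}
Let $M$ and $M'$ be $\ku$-diagrams. Assume that $\Ext^i(M/u,G)=0$ for all $i>d$ and all modules~$G$, and that $\pi_iM'=0$ for $i<d$. Then the map $M'\to\Sigma^d\pi_dM'$ induces an isomorphism $[M,M']\cong\Ext^d(M/u,\pi_dM')$.
\end{lemma}

\begin{proof}
By adjunction, the spectrum of maps $M\to\Sigma^jG$ has $\pi_i=\Ext^{j-i}(M/u,G)$, so it is $(j-d)$-connective. The Postnikov tower of $\tau_{>d}M'$ now shows that the spectrum of maps $M\to\tau_{>d}M'$ is $1$-connective. The claim follows from the long exact sequence.
\end{proof}

\section{The invariant}

In this section, we describe the functor $\Z\otimes_\ku-$ on complexes in algebraic terms and use it to define our invariant.

Let $F$ be a free Abelian group. Let $J$ be the augmentation ideal of its group ring, write $\bar a=[a]-[0]\in J$ for $a\in F$, and let $F\mathbin{\hat\otimes}F$ be the quotient of $F\otimes F$ by all $a\otimes b+b\otimes a$. Define a complex in degrees $3,2,1,0$ by
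\[
 \Theta(F)=\bigl(F\longrightarrow F\mathbin{\hat\otimes}F\longrightarrow F\otimes F\longrightarrow J/J^3\bigr),
\]
with differentials $a\mapsto a\otimes a$, $a\otimes b\mapsto a\otimes b-b\otimes a$ and $a\otimes b\mapsto\bar a\bar b$. Since $J/J^2=F$ and $J^2/J^3$ is the symmetric square of~$F$, its homology is~$F$ in degree~$0$ and $2F\cong F$ in degree~$3$. Given a complex~$C$ with homology in non-negative degrees, represent it by a simplicial $\Lat$-module whose values are free groups, apply~$\Theta$, and let $\Theta(C)$ be the total complex. This defines a functor on the derived category together with a natural exact triangle
\begin{equation}\label{eq:theta}
 \Sigma^3C\to\Theta(C)\to C\to\Sigma^4C.
\end{equation}

For $M=\ku$, the triangle~\eqref{eq:bott} gives a $\ku$-linear map $\kappa\colon\Z\to\Sigma^3\Z$. As a map of spectra, this is the first $k$-invariant of~$\ku$, which is the non-zero operation $\beta\mathrm{Sq}^2$~\cite{Adams}. The homotopy groups of $\Z\otimes_\ku\Z$ are~$\Z$ in degrees $0$ and~$3$ and vanish otherwise. We identify~$\pi_3$ with~$\Z$ by means of the $\Z$-linear extension of~$\kappa$.

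\begin{lemma}\label{lem:maclane}
There is a natural equivalence $\Theta(C)\simeq\Z\otimes_\ku C$. It takes $\Theta(C)\to C$ to the multiplication map and respects the identifications of the fibres with $\Sigma^3C$.
\end{lemma}

\begin{proof}
Both sides are computed pointwise and preserve filtered colimits and realizations of simplicial objects. So it suffices to compare them as functors on the category~$\mathcal F$ of finitely generated free Abelian groups. Let $I$ be the inclusion of~$\mathcal F$ into Abelian groups. Both functors have homology~$I$ in degrees $0$ and~$3$ and no other homology. They are therefore classified by elements of $\Ext^4(I,I)$, computed among all functors from~$\mathcal F$ to Abelian groups. These $\Ext$-groups form the Mac Lane cohomology of~$\Z$~\cite{JP}, and $\Ext^3(I,I)=0$, $\Ext^4(I,I)=\Z/2$ by~\cite{FP}. It remains to see that neither class vanishes.

Suppose that $\Z\otimes_\ku F$ splits naturally. Composing the unit with the projection to $\Sigma^3F$ gives a natural map of spectra $F\to\Sigma^3F$. For $F=\Z$ it is~$\kappa$, because $\Ext^3_\Z(\Z,\Z)=0$. Evaluation at~$\Z$ identifies additive functors from~$\mathcal F$ to spectra with $\Z$-module spectra (see \cite[\S7.2.2]{Lurie}). So $\kappa$ underlies a $\Z$-linear map and hence is null, a contradiction.

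Let $\Theta'$ be $\Theta$ without its term of degree~$3$. It defines a class in $\Ext^3(I,I/2)$ whose Bockstein is the class of~$\Theta$. This Bockstein map is injective since $\Ext^3(I,I)=0$. So if the class of~$\Theta$ vanishes, there is a chain map $g\colon P\to\Theta'$ from a projective resolution of~$I$ that is the identity on~$H_0$. Let $a,b$ be a basis of~$\Z^2$. Choose $x(a)\in P_0(\Z a)$ lifting~$a$, and then $y(a,b)\in P_1(\Z^2)$ and $z(a,b)\in P_2(\Z^2)$ with
\[
 dy(a,b)=x(a)+x(b)-x(a+b),\qquad dz(a,b)=y(a,b)-y(b,a);
\]
other arguments are substituted by functoriality. We have $gx(a)=\bar a+m\bar a^2$ for some integer~$m$, and thus $d\,gy(a,b)=-(1+2m)\bar a\bar b$. Therefore $gy(a,b)=s\,a\otimes b+t\,b\otimes a$ with $s+t$ odd, and
\[
 gz(a,b)=(s-t)\,a\otimes b+\varepsilon_1\,a\otimes a+\varepsilon_2\,b\otimes b
\]
with $\varepsilon_1,\varepsilon_2\in\Z/2$. The elements $z(a,a)$ and $z(a,b)+z(b,a)$ are cycles, hence boundaries, and so $g$ kills them. The first gives $\varepsilon_1+\varepsilon_2=1$ and the second gives $\varepsilon_1+\varepsilon_2=0$, a contradiction.
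\end{proof}

For an admissible complex~$C$ and a module~$G$, the triangle~\eqref{eq:theta} and Lemma~\ref{lem:dimension} yield an exact sequence
\begin{equation}\label{eq:torsor}
 \Ext^3(C,G)\rightarrowtail[\Theta(C),\Sigma^3G]\twoheadrightarrow\Hom(H_0C,G).
\end{equation}

\begin{definition}
An \emph{admissible pair} $(C,k)$ consists of an admissible complex~$C$ and a morphism $k\colon\Theta(C)\to\Sigma^3H_0C$ in the derived category that is mapped to the identity in~\eqref{eq:torsor}. An \emph{isomorphism} $(C,k)\to(C',k')$ is an isomorphism $\varphi\colon C\to C'$ in the derived category with $k'\circ\Theta(\varphi)=\varphi_0\circ k$, where $\varphi_0=H_0\varphi$.
\end{definition}

By~\eqref{eq:torsor}, the possible~$k$ for a given~$C$ form a torsor under $\Ext^3(C,H_0C)$.

Let $N$ be a $\KU$-diagram. By Lemma~\ref{lem:maclane}, the $\ku$-linear composite
\[
 \Cx(N)\xrightarrow{\partial}\Sigma^3M\to\Sigma^3\pi_0N
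\]
corresponds to a morphism of complexes $k(N)\colon\Theta(\Cx(N))\to\Sigma^3\pi_0N$. We use the same symbol for both. Its restriction to $\Sigma^3\Cx(N)$ induces the identity of~$\pi_0N$. Indeed, this holds for $N=\KU_U$ by our normalization, and it follows in general because every element of $\pi_0N(U)$ comes from a morphism $\KU_U\to N$. So a $\K$-cosheaf~$N$ with vanishing exponential maps gives an admissible pair $(\Cx(N),k(N))$. For $N=\bK(A)$, this is our invariant $(\Cx(A),k(A))$.

\section{A universal coefficient theorem}

In this section, we determine which morphisms of complexes come from $\KU$-diagrams. Let $N$ be a $\K$-cosheaf with vanishing exponential maps and $N'$ any $\KU$-diagram. Write $M,M'$ for their connective covers, $C,C'$ for their complexes and $k,k'$ for the associated classes. For $\varphi\colon C\to C'$, the sequence~\eqref{eq:torsor} shows that
\[
 o(\varphi)=k'\circ\Theta(\varphi)-\varphi_0\circ k
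\]
belongs to $\Ext^3(C,\pi_0N')$.

\begin{proposition}\label{pro:lifting}
A morphism $\varphi\colon C\to C'$ is of the form $\Cx(f)$ with $f\colon N\to N'$ if and only if $o(\varphi)=0$.
\end{proposition}

\begin{proof}
Since $N=\KU\otimes_\ku M$ and $M$ is connective, we have $[N,N']\cong[M,M']$. Moreover, $[M,C']\cong[C,C']$ by adjunction, the right side being $\Z$-linear. The triangle~\eqref{eq:bott} for~$N'$ thus gives an exact sequence
\begin{equation}\label{eq:long}
 [M,\Sigma^{-1}C']\to[M,\Sigma^2M']\to[N,N']\xrightarrow{\Cx}[C,C']\to[M,\Sigma^3M'].
\end{equation}
By Lemmas \ref{lem:dimension} and~\ref{lem:postnikov}, the last group is $[M,\Sigma^3\pi_0N']\cong\Ext^3(C,\pi_0N')$. The last map takes~$\varphi$ to $k'\varphi r$. Since $kr=0$, this equals $(k'\varphi-\varphi_0k)r$, which corresponds to $o(\varphi)$ under the adjunction.
\end{proof}

\begin{theorem}\label{thm:uct}
Let $X$ be finite and let $A$ and~$B$ be separable \Cstar{}algebras over~$X$. Assume that $A$ belongs to $\Boot(X)$ and has vanishing exponential maps. There is a natural exact sequence
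\begin{multline*}
 \Hom\bigl(\XK_0(A),\XK_1(B)\bigr)\to\Ext^2\bigl(\Cx(A),\XK_0(B)\bigr)\\
 \to\KK_0(X;A,B)\twoheadrightarrow[\Cx(A),\Cx(B)],
\end{multline*}
where the complexes are restricted to~$X^\op$ and all algebraic terms are computed over~$\Z X$.
\end{theorem}

\begin{proof}
We identify the terms of~\eqref{eq:long}. The first is $\Hom(\pi_0N,\pi_1N')$, because $M$ is connective and $\Sigma^{-1}C'$ has no homotopy in positive degrees. By Lemmas \ref{lem:dimension}(a) and~\ref{lem:postnikov}, the second is $\Ext^2(C,\pi_0N')$ and the last is zero. The third is $\KK_0(X;A,B)$ by Proposition~\ref{pro:comparison}. Lemma~\ref{lem:kan} allows us to restrict to~$X^\op$; for the first term, note that it is the group of morphisms from~$C$ to the module $\pi_1N'$.
\end{proof}

If the index maps of~$A$ vanish as well, then $\Cx(A)$ is the direct sum of its two shifted homology modules, and the terms above reduce to the $\Hom$- and $\Ext^1$-groups of \cite[Theorem~5.2]{Bentmann}.

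\section{The range of the invariant}

In this section, we realize admissible pairs by $\K$-cosheaves and $\K$-cosheaves by Kirchberg $X$-algebras.

\begin{proposition}\label{pro:range_pairs}
Every admissible pair is isomorphic to $(\Cx(N),k(N))$ for a $\K$-cosheaf~$N$ with vanishing exponential maps.
\end{proposition}

\begin{proof}
Let $C$ be admissible. By Lemma~\ref{lem:dimension} and the Eilenberg swindle, it is equivalent to a complex $Q_3\to Q_2\to Q_1\to Q_0$ of countable free modules. Let $\tilde Q_j$ be the free $\ku$-diagram with $\pi_0\tilde Q_j=Q_j$. We construct connective $\ku$-diagrams~$M^j$ with $M^j/u\simeq Q_{\leq j}$, starting from $M^0=\tilde Q_0$. For $j\leq2$, the map $\pi_jM^j\to H_j(Q_{\leq j})$ is onto because $\pi_{j-3}M^j=0$. So the differential lifts to a map $Q_{j+1}\to\pi_jM^j$, that is, to a morphism $\Sigma^j\tilde Q_{j+1}\to M^j$. Let $M^{j+1}$ be its cone. Then $M=M^3$ satisfies $M/u\simeq C$.

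As $C$ has no homology above degree~$1$, the map $u\colon\pi_iM\to\pi_{i+2}M$ is bijective for $i\geq0$. So $M$ is the connective cover of $N=M[u^{-1}]$, and $\Cx(N)\simeq C$. A connective $\ku$-module vanishes if its reduction modulo~$u$ does. Hence $M$ and~$N$ are homotopy cosheaves. Since $C(V,U)$ has no homology above degree~$1$ either, $M(V,U)$ is the connective cover of $N(V,U)$. The map $\pi_0M(V)\to\pi_0M(V,U)$ is onto, so $N$ has vanishing exponential maps.

It remains to vary~$k$. Every class in $\Ext^3(C,H_0C)$ is represented by a map $e\colon Q_3\to H_0C=\pi_0M^2$. Let $\alpha\colon Q_3\to\pi_2M^2$ be the last attaching map above. Then $\alpha+ue$ is another lift of the differential; call its cone~$M_e$. There is an equivalence $\varphi\colon M_e/u\to M/u$ compatible with the maps from $M^2/u$. The maps $M^2\to M$ and $\varphi r\colon M_e\to M/u$ extend to a morphism from the triangle
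\[
 M^2\to M_e\to\Sigma^3\tilde Q_3\to\Sigma M^2\qquad\text{to}\qquad M\to M/u\to\Sigma^3M\to\Sigma M.
\]
Its third component is given by a map $\theta\colon Q_3\to\pi_0M$. The last square says that, up to sign, $u\theta$ is the image of $\alpha+ue$ in $\pi_2M$, which is~$ue$. Thus $\theta=\pm e$. The middle square says that~$\theta$ represents $o(\varphi)$. So, as $e$ varies, the class of $M_e[u^{-1}]$ runs through the whole torsor of possible~$k$.
\end{proof}

We will use the following case of Gabe's existence theorem \cite[Theorem~E]{Gabe}. Let $B$ and~$B'$ be separable nuclear \Cstar{}algebras over a finite space~$Y$, where $B'$ is $\Cuntz_\infty$-absorbing and has finitely many ideals. Then every class in $\KK_0(Y;B,B')$ is represented by a \emph{$Y$-full} \Star{}homomorphism: the image of each $b\in B$ generates the ideal $B'(U)$, where $U$ is the smallest open set with $b\in B(U)$.

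\begin{lemma}\label{lem:existence}
Let $B$ and $B'$ be stable Kirchberg algebras over finite spaces $Y$ and~$Y'$, with $B$ in $\Boot(Y)$. Let $\lambda\colon\Open(Y)\to\Open(Y')$ preserve unions and~$\emptyset$. Every morphism $f\colon\bK(B)\to\bK(B')\circ\lambda$ is induced by a \Star{}homomorphism $B\to B'$ under which $B(U)$ generates the ideal $B'(\lambda U)$ for all~$U$.
\end{lemma}

\begin{proof}
Let $Z=\{(y,y')\mid y'\in\lambda(U_y)\}\subseteq Y\times Y'$, with projections $p$ and~$q$. Then $q$ is an open map, $q(U_z)=U_{q(z)}$, and $q(p^{-1}U)=\lambda U$. By Lemma~\ref{lem:kan} and Proposition~\ref{pro:comparison}, there are a stable Kirchberg $Z$-algebra~$D$ in $\Boot(Z)$ and a morphism $c\colon\bK(D)\to\bK(B')\circ q$ of diagrams on $\Open(Z)$ that is an equivalence at all~$U_z$.

The value of $\bK(D)$ at $p^{-1}U_y$ is the colimit of the $\K$-theory spectra of $B'(U_{q(z)})$ over $z\in p^{-1}U_y$, ordered by inclusion of the sets~$U_z$. The subset $\{y\}\times\lambda(U_y)$ is cofinal, since $(y,y')$ is its least element above $(y_1,y')$. Hence $c$ is an equivalence at $p^{-1}U_y$ as well. By Lemma~\ref{lem:kan}, $f$ lifts along~$c$ to a morphism $\bK(B)\to\bK(D)\circ p^{-1}$. View~$D$ as an algebra over~$Y$ and realize this morphism by a $Y$-full \Star{}homomorphism $B\to D$. Then $B(U)$ generates $D(p^{-1}U)$.

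As $q$ is left adjoint to~$q^{-1}$ on open sets, $c$ corresponds to a morphism $\bK(D)\circ q^{-1}\to\bK(B')$. View~$D$ as an algebra over~$Y'$ and realize this by a $Y'$-full \Star{}homomorphism $D\to B'$. It induces~$c$, and $D(O)$ generates $B'(qO)$ for every open $O\subseteq Z$. The composite $B\to D\to B'$ is as required.
\end{proof}

\begin{proposition}\label{pro:range_algebras}
Let $X$ be sober with a basis of compact open sets. Every $\K$-cosheaf~$N$ is equivalent to $\bK(A)$ for a stable Kirchberg $X$-algebra~$A$ with ideals in~$\Boot$.
\end{proposition}

\begin{proof}
Let $S\subseteq\Lat$ be the set of compact open sets. It is closed under finite unions, but need not be closed under intersections. Let $\Lat'\subseteq\Lat$ be a finite sublattice containing~$\emptyset$; it is isomorphic to $\Open(Y)$ for a finite $T_0$-space~$Y$. A \emph{shrinking} of~$\Lat'$ is a union-preserving map $\iota\colon\Lat'\to S$ with $\iota U\subseteq U$ for all~$U$ and $\iota V=V$ for $V\in\Lat'\cap S$. Given compact open sets $W_y\subseteq U_y$ for $y\in Y$, the formula $\iota U=\bigcup_{y\in U}W_y$ defines a shrinking once the~$W_y$ are large enough. Hence the shrinkings form a countable directed set with $\bigcup_\iota\iota U=U$, and
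\begin{equation}\label{eq:shrinking}
 N|_{\Lat'}\simeq\colim_\iota N\circ\iota.
\end{equation}

We construct, starting from $\Lat_0=\{\emptyset\}$ and $B_0=0$,
\begin{itemize}
\item an increasing sequence of finite sublattices $\Lat_n\cong\Open(Y_n)$ with union~$\Lat$, and shrinkings~$\iota_n$ of~$\Lat_n$ with values in $\Lat_{n+1}$;
\item stable Kirchberg $Y_n$-algebras~$B_n$ in $\Boot(Y_n)$ such that $\bK(B_n)$ is a finite cell diagram, and morphisms $\alpha_n\colon\bK(B_n)\to N\circ\iota_n$;
\item \Star{}homomorphisms $\beta_n\colon B_n\to B_{n+1}$ under which $B_n(U)$ generates the ideal $B_{n+1}(\iota_nU)$, with $\alpha_{n+1}\circ\bK(\beta_n)=\alpha_n$ up to homotopy.
\end{itemize}
The last equation makes sense because $\iota_{n+1}\iota_n=\iota_n$.

Given stage~$n$, choose $\Lat_{n+1}$ to contain $\Lat_n$, its image under~$\iota_n$, and the $n$th element of~$\Lat$. Write $N|_{\Lat_{n+1}}$ as the colimit of a sequence of finite cell diagrams~$D_i$ that are $\K$-cosheaves on $Y_{n+1}$. Since $\bK(B_n)$ is compact, $\alpha_n$ factors through $D_i\circ\iota_n$ for large~$i$. By increasing~$i$, we can ensure two more things. First, finitely many given elements of the groups $\pi_*N(V)$, $V\in\Lat_{n+1}\cap S$, come from~$D_i$. Secondly, finitely many given elements of the groups $\K_*(B_n(V))$, $V\in\Lat_n\cap S$, that are killed by~$\alpha_n$ vanish already in~$D_i$. Realize~$D_i$ by~$B_{n+1}$ using Proposition~\ref{pro:comparison}, and the morphism $\bK(B_n)\to D_i\circ\iota_n$ by~$\beta_n$ using Lemma~\ref{lem:existence}. By~\eqref{eq:shrinking} and compactness, $D_i\to N|_{\Lat_{n+1}}$ factors through $N\circ\iota_{n+1}$ for some shrinking $\iota_{n+1}$. This defines $\alpha_{n+1}$ and completes the step. All groups involved are countable, so a diagonal choice of the given elements yields
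\begin{equation}\label{eq:limit}
 \varinjlim_n\K_*(B_n(V))\cong\pi_*N(V)\qquad\text{for all }V\in S.
\end{equation}

Let $A=\varinjlim B_n$. All ideals in the~$B_n$ are compact. The ideal lattice of~$A$ is therefore the ideal completion of the join-semilattice $\varinjlim(\Lat_n,\iota_n)=S$, which is $\Open(X)$. Since $X$ and $\Prim(A)$ are sober, $A$ is tight over~$X$. Explicitly, $A(U)=\varinjlim B_n(\rho_nU)$, where $\rho_nU$ is the largest $W\in\Lat_n$ with $\iota_nW\subseteq U$. In particular, $A$ is nuclear with ideals in~$\Boot$, and $\bK(A)\simeq\colim\bK(B_n)\circ\rho_n$. The morphisms $\bK(B_n)\circ\rho_n\to N\circ\iota_n\rho_n\to N$ are compatible up to homotopy and so give a morphism $\bK(A)\to N$. For $V\in S$ and large~$n$, we have $V\subseteq\rho_nV$ and $\iota_n\rho_nV=V$, so that $A(V)=\varinjlim B_n(V)$. By~\eqref{eq:limit}, our morphism is an equivalence at all $V\in S$. It is then an equivalence on~$\Lat$, because each set in~$\Lat$ is an increasing union of sets in~$S$. Finally, replace~$A$ by $A\otimes\Cuntz_\infty\otimes\Compacts$.
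\end{proof}

\section{Classification in real rank zero}

In this section, we assemble the classification theorem, simplify the invariant in special cases, and show that these simplifications have limits. The assumptions on~$X$ in the next theorem hold for the primitive ideal space of every separable \Cstar{}algebra of real rank zero.

\begin{theorem}\label{thm:main}
Let $X$ be a sober second countable space with a basis of compact open sets. The assignment $A\mapsto(\Cx(A),k(A))$ induces a bijection between the isomorphism classes of
\begin{itemize}
\item stable real-rank-zero Kirchberg $X$-algebras with ideals in~$\Boot$,
\item admissible pairs.
\end{itemize}
For every isomorphism $\varphi\colon(\Cx(A),k(A))\to(\Cx(B),k(B))$, there is a \Star{}isomorphism $A\to B$ over~$X$ that induces $H_*\varphi$ on~$\OK_*$.

If $X$ is compact, the same holds for unital algebras and admissible pairs with a distinguished element of $H_0C(X)$, the class of the unit.
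\end{theorem}

\begin{proof}
An isomorphism~$\varphi$ of pairs has $o(\varphi)=0$. By Proposition~\ref{pro:lifting}, it lifts to $f\colon\bK(A)\to\bK(B)$. This is bijective on $\pi_0$ and~$\pi_1$ and hence an equivalence. Proposition~\ref{pro:isomorphism} provides the \Star{}isomorphism. Propositions \ref{pro:range_pairs} and~\ref{pro:range_algebras} realize every admissible pair by an algebra with vanishing exponential maps, and this algebra has real rank zero by \cite[Theorem~4.2]{PR}.

Let $X$ be compact. Then our stable algebras contain full projections, and all their non-zero projections are properly infinite. By~\cite{Cuntz}, every class in~$\K_0$ is represented by a full projection, which is unique up to Murray--von Neumann equivalence. Passing to corners gives the unital range result. If $A$ and~$B$ are unital and $\varphi$ preserves the unit class, the resulting isomorphism $A\otimes\Compacts\to B\otimes\Compacts$ maps $1_A\otimes e_{11}$ to a projection equivalent to $1_B\otimes e_{11}$. Conjugating by a partial isometry gives an isomorphism $A\to B$ over~$X$ with the same effect on~$\OK_*$.
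\end{proof}

Let $\delta(A)\in\Ext^2(\OK_0(A),\OK_1(A))$ be the class of $\Cx(A)$.

\begin{corollary}
Let $A$ and $B$ be stable real-rank-zero Kirchberg $X$-algebras with ideals in~$\Boot$. Assume that $\K_1(A(V\setminus U))$ is torsion-free for all $U\subseteq V$ in~$\Lat$, or that $\K_*(A(U))$ is finitely generated for all $U\in\Lat$. Then every isomorphism $\OK_*(A)\cong\OK_*(B)$ that preserves~$\delta$ lifts to a \Star{}isomorphism over~$X$.
\end{corollary}

\begin{proof}
The isomorphism comes from some $\varphi\colon\Cx(A)\to\Cx(B)$, and $o(\varphi)=0$ by Lemma~\ref{lem:dimension}(b) or~(c).
\end{proof}

For finite~$X$, we restrict $\Cx(A)$ to~$X^\op$ and write $\XK\delta(A)$ for the resulting triple $(\XK_0(A),\XK_1(A),\delta)$, with $\delta\in\Ext^2_{\Z X}(\XK_0(A),\XK_1(A))$.

\begin{theorem}\label{thm:finite}
Let $X$ be any finite $T_0$-space and consider stable Kirchberg $X$-algebras with simple subquotients in~$\Boot$.
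\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $A$ and~$B$ have real rank zero, every isomorphism $\XK\delta(A)\cong\XK\delta(B)$ lifts to a \Star{}isomorphism over~$X$.
\item A triple $(M_0,M_1,\delta)$ comes from an algebra of real rank zero if and only if $\delta$ is the class of an exact sequence of $\Z X$-modules
\[
 0\to M_1\to G_1\to G_0\to M_0\to0
\]
in which $G_0$ and~$G_1$ are restrictions of flabby cosheaves.
\item Both statements hold with intermediate cancellation in place of real rank zero if $\XK\delta$ is applied to the suspension, which exchanges $\K_0$ and~$\K_1$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:dimension}(a), each admissible complex carries a unique~$k$. By Lemma~\ref{lem:kan}, an isomorphism of triples comes from an isomorphism of admissible complexes. So~(1) follows from Theorem~\ref{thm:main}.

For~(2), we must show that the admissible complexes are the cones of maps between flabby cosheaves. Such a cone is admissible, since $G(V,U)$ is concentrated in degree zero for a flabby cosheaf~$G$. Conversely, let $C$ be admissible. Choose a countable sum~$G_0$ of modules $\Z_{U_x}$ and a morphism $G_0\to C$ that is onto on $H_0C(U_x)$ for all~$x$. The Mayer--Vietoris sequence shows that $H_0C(V)$ is generated by the images of $H_0C(U_x)$, $x\in V$. So the morphism is onto on all $H_0C(V)$ and hence on all $H_0C(V,U)$. Its fibre~$G_1$ is a homotopy cosheaf, and the long exact sequence shows that every $G_1(V,U)$ is concentrated in degree zero. Thus $G_1$ is a flabby cosheaf, as is~$G_0$.

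Intermediate cancellation is equivalent to the vanishing of the index maps \cite[Proposition~3.10]{Bentmann}, and these are the exponential maps of $\Sigma^{-1}\bK(A)$. Our arguments apply to this $\K$-cosheaf and give~(3).
\end{proof}

Taking the zero map $G_1\to G_0$ in~(2) removes the unique path assumption from \cite[Theorem~6.3]{Bentmann}. Taking a free presentation shows that every countable $\Z X$-module occurs as $\XK_0(A)$ in real rank zero.

Next we let $X$ be infinite again and keep both vanishing conditions of~\cite{Bentmann}. The morphism $\Sigma\OK_1(A)\to\Cx(A)$ restricts $k(A)$ to a class
\[
 \delta'(A)\in[\Theta(\Sigma\OK_1(A)),\Sigma^3\OK_0(A)]\cong\Ext^2(\OK_1(A),\OK_0(A)),
\]
where the isomorphism comes from~\eqref{eq:theta}.

\begin{corollary}\label{cor:boundary}
Let $X$ be as in Theorem~\textup{\ref{thm:main}}. Stable Kirchberg $X$-algebras with ideals in~$\Boot$ and vanishing index and exponential maps are classified by $(\OK_0,\OK_1,\delta,\delta')$, and every isomorphism of this invariant lifts. Its range consists of all pairs of flabby cosheaves with arbitrary classes $\delta$ and~$\delta'$.
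\end{corollary}

\begin{proof}
Both kinds of boundary maps vanish if and only if $G_0=\OK_0(A)$ and $G_1=\OK_1(A)$ are flabby cosheaves. Conversely, any complex~$C$ whose two homology modules $G_0,G_1$ are flabby cosheaves is admissible. Lemma~\ref{lem:dimension}(b), applied to~$G_0$, gives $\Ext^i(G_0,G)=0$ for $i\geq3$. So the restriction map $\Ext^3(C,G)\to\Ext^2(G_1,G)$ is bijective. It takes $o(\varphi)$ to $\delta'(B)\varphi_1-\varphi_0\delta'(A)$, and it identifies the torsor of all~$k$ with $\Ext^2(G_1,G_0)$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{example}\label{exa:infinite}
The class~$k$ cannot be omitted in general; compare the examples in~\cite{DM}. Let $X=\N\cup\{\infty\}$ be the one-point compactification, $\Lat$ the lattice of compact open sets and $T_n=\{n,n+1,\dotsc,\infty\}$. Consider the flabby cosheaves
\[
 G_0(U)=\bigoplus_{m\in U\cap\N}\Z/2,\qquad G_1=\colim_n\Z_{T_n}\otimes\Z/2.
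\]
Thus $G_1(U)$ is $\Z/2$ if $\infty\in U$ and zero otherwise. The Milnor sequence gives
\[
 \Ext^2(G_1,G_0)\cong\varprojlim\nolimits^1_n\bigoplus_{m\geq n}\Z/2\cong\prod_\N\Z/2\Bigm/\bigoplus_\N\Z/2\neq0.
\]
By Corollary~\ref{cor:boundary}, there are algebras $A$ and~$B$ with $\Cx(A)\cong\Cx(B)\cong G_0\oplus\Sigma G_1$ and $\delta'(A)=0\neq\delta'(B)$. They are not isomorphic.
\end{example}

\begin{example}\label{exa:diamond}
Real rank zero and intermediate cancellation cannot both be dropped from Theorem~\ref{thm:finite}. Let $X=\{a,b,c,d\}$ with $U_a=\{a\}$, $U_b=\{a,b\}$, $U_c=\{a,c\}$ and $U_d=X$. A $\K$-cosheaf with the values $\KU/2$, $0$, $0$, $\KU$ on these four sets is given by a map $\Sigma\KU/2\to\KU$. Take the zero map and the Bockstein map, and realize them by Kirchberg $X$-algebras. The two algebras have the same~$\XK_0$ and have $\XK_1=0$, so the $\Ext^2$-classes in both directions vanish. But the $\K_0$-group of the simple quotient at~$d$ is $\Z\oplus\Z/2$ for the first algebra and~$\Z$ for the second.
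\end{example}

\begin{remark}
For infinite~$X$, we have controlled the \Star{}isomorphism in Theorem~\ref{thm:main} only on the groups $\K_*(A(U))$. We do not claim that it induces~$\varphi$ itself in the derived category, nor have we computed $\KK(X;A,B)$ in this case.
\end{remark}

\section{Graph \Cstar{}algebras and their extensions}

In this section, $X$ is finite. We show that the class~$\delta$ can be traded for index maps when the simple subquotients have free $\K_1$-groups.

Put $U_x'=U_x\setminus\{x\}$. The \emph{reduced filtered $\K$-theory} $\FKR(A)$ \cite{Restorff,ABK1} consists of the groups and maps
\[
 \K_1\bigl(A(\{x\})\bigr)\xrightarrow{\partial_x}\K_0\bigl(A(U_x')\bigr)\to\K_0\bigl(A(U_x)\bigr),\qquad x\in X,
\]
together with the maps $\K_0(A(U_y))\to\K_0(A(U_x'))$ for the closed points~$y$ of~$U_x'$.

\begin{theorem}\label{thm:reduced}
Let $A$ and $B$ be stable real-rank-zero Kirchberg $X$-algebras with simple subquotients in~$\Boot$. Assume that $\K_1(A(\{x\}))$ is free for all $x\in X$. Then every isomorphism $\FKR(A)\cong\FKR(B)$ lifts to a \Star{}isomorphism over~$X$.
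\end{theorem}

\begin{proof}
The given isomorphism contains a module isomorphism $\varphi_0\colon\XK_0(A)\to\XK_0(B)$ and isomorphisms $\varphi_x\colon\K_1(A(\{x\}))\to\K_1(B(\{x\}))$. By Lemma~\ref{lem:dimension}, $\Ext^2(\Cx(A),-)$ vanishes. With Lemma~\ref{lem:kan}, this has two consequences. First, $\varphi_0$ lifts to a morphism $\psi\colon\Cx(A)\to\Cx(B)$. Secondly, $\Cx(A)$ is equivalent to a complex $Q_1\to Q_0$ with
\[
 Q_1=\bigoplus_x\Z_{U_x}\otimes F_x,\qquad Q_0=\bigoplus_x\Z_{U_x}\otimes F_x'
\]
for free Abelian groups $F_x,F_x'$. By Lemma~\ref{lem:admissible}, $\K_1(A(\{x\}))$ is the kernel of the induced map $F_x\to F_x'$. It is a direct summand of~$F_x$, since the image of this map is free.

The group $\K_0(A(U_x'))$ is generated by the images of the groups $\K_0(A(U_y))$ for the closed points~$y$ of~$U_x'$. So $\psi$ induces the given isomorphism on it. The map $\psi_x\colon\K_1(A(\{x\}))\to\K_1(B(\{x\}))$ induced by~$\psi$ commutes with the index maps, and therefore $\partial_x\circ(\varphi_x-\psi_x)=0$. By exactness and freeness, $\varphi_x-\psi_x$ lifts to $\K_1(B(U_x))$. Extend this lift to $h_x\colon F_x\to\K_1(B(U_x))$. The maps~$h_x$ define a module map $h\colon Q_1\to\OK_1(B)$. The composite
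\[
 \eta\colon\Cx(A)\to\Sigma Q_1\xrightarrow{\Sigma h}\Sigma\OK_1(B)\to\Cx(B)
\]
vanishes on~$H_0$ and induces $\varphi_x-\psi_x$ on $\K_1(A(\{x\}))$.

Thus $\psi+\eta$ induces the given isomorphism on~$\FKR$. It is also bijective on $\K_0(A(\{x\}))$, which is the cokernel of $\K_0(A(U_x'))\to\K_0(A(U_x))$. So it is an equivalence on all the cones at $(U_x,U_x')$, and hence an equivalence by induction on open sets. By Lemma~\ref{lem:dimension}(a) and Propositions \ref{pro:lifting} and~\ref{pro:isomorphism}, it equals $\Cx(\alpha)$ for a \Star{}isomorphism~$\alpha$ over~$X$.
\end{proof}

\begin{corollary}\label{cor:graph}
Every isomorphism between the reduced filtered $\K$-theories of two purely infinite tight graph \Cstar{}algebras over~$X$ lifts to a stable isomorphism. A Kirchberg $X$-algebra is stably isomorphic to a graph \Cstar{}algebra if and only if it has real rank zero and its simple subquotients belong to~$\Boot$ and have free $\K_1$-groups.
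\end{corollary}

\begin{proof}
Purely infinite graph \Cstar{}algebras have real rank zero~\cite{HS}. Their simple subquotients are stably isomorphic to graph \Cstar{}algebras, so they belong to~$\Boot$ and have free $\K_1$-groups. This gives the first claim, by Theorem~\ref{thm:reduced}, and the necessity in the second. Conversely, if $A$ has real rank zero and all $\K_1(A(\{x\}))$ are free, the range theorem of~\cite{ABK2} provides a purely infinite tight graph \Cstar{}algebra over~$X$ with the same~$\FKR$. Apply Theorem~\ref{thm:reduced} to the stabilizations.
\end{proof}

\begin{corollary}
Let $I\rightarrowtail A\twoheadrightarrow B$ be an extension in which $I$ and~$B$ are stably isomorphic to purely infinite graph \Cstar{}algebras with finitely many ideals. Then $A$ is stably isomorphic to a graph \Cstar{}algebra if and only if the exponential map $\K_0(B)\to\K_1(I)$ vanishes.
\end{corollary}

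\begin{proof}
The algebra~$A$ is separable and nuclear, has finitely many ideals, and absorbs~$\Cuntz_\infty$ by \cite[Theorem~4.3]{TW}. Its simple subquotients are those of $I$ and~$B$. By \cite[Propositions 3.5 and~3.7]{Bentmann}, it has real rank zero if and only if the exponential map vanishes. Now use Corollary~\ref{cor:graph}.
\end{proof}

\end{document}
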